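\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\def\R{{\mathbb R}}
\def\HH{{\mathcal H}}
\def\EE{{\mathcal E}}
\def\RR{{\mathcal R}}
\def\e{\varepsilon}
\def\d{\delta}
\def\f{\varphi}
\def\l{\lambda}
\def\k{\varkappa}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Riesz potentials and rectifiability]
{Vector-valued Riesz potentials:\\
rectifiability and capacity in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the $n$-Riesz transform is bounded in $L^2$ on a set of finite $n$-dimensional Hausdorff measure in
$\R^d$, then the set is rectifiable. This holds for all $2\le n<d$, without Ahlfors--David regularity and without any
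assumption on the lower density. Consequently, a compact set of finite measure has zero Riesz capacity exactly when it
is purely unrectifiable. For non-integer $s$ we show that compact sets of finite $s$-dimensional measure have zero
capacity if their Assouad dimension is less than the next integer. The main tool is a monotonicity formula for the
distance to the support of a reflectionless measure.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the sets of finite $s$-dimensional measure in $\R^d$ on which the $s$-Riesz transform can be
bounded. Our main result is that for integer $s$ these sets are rectifiable, whatever the codimension. For non-integer
$s$ we exclude such sets under an additional assumption on the Assouad dimension.

The starting point is \cite{ENV1}, where the Riesz transform is bounded above by Wolff's potential, and the
corresponding capacity is thereby bounded below. That paper ends with a question about the opposite estimate. To prove
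that a capacity is small one has to show that the Riesz transform is large. For general measures this has been done in
two ways: by positivity of the symmetrized kernel when $s\le1$ \cite{L,MPV}, and by the maximum principle when
$s\ge d-1$ \cite{ENV2,NTV1,NTV2,JNRT}. Neither tool is available for $1<s<d-1$. In this range the integer case was
recently settled for Ahlfors--David regular measures \cite{O}. But a set of finite measure may have zero lower density
almost everywhere.

The classical way to get information from a bounded Riesz transform is to look at a point where an empty ball touches
the support \cite{MP,Vi}. This gives nothing if the density tends to zero at that point. We use all empty balls at once.
Their contributions add up to an exact divergence, and the resulting estimate needs no lower bound on the density.

\section{Definitions and notation}

Throughout, $1<s<d$ and $n$ is the integer part of $s$. Positive constants $c,C$ depend only on $d$ and $s$ unless the
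context shows otherwise. Balls are open, $B_t=B(0,t)$, and a \emph{dyadic} number is an integer power of $2$. Measures
are nonnegative Radon measures. Put
$$
K^s(x)=\frac{x}{|x|^{s+1}},\qquad
\mathfrak R^s_{\mu,\e}f(x)=\int_{|y-x|>\e}K^s(y-x)f(y)\,d\mu(y),\qquad R^s_{\mu,\e}=\mathfrak R^s_{\mu,\e}1 .
$$
Let $\Theta^*(x)=\limsup_{t\to0}t^{-s}\mu(B(x,t))$. By $\Sigma_s$ we denote the class of measures with
$\mu(B(x,t))\le t^s$ for all balls. For $\mu\in\Sigma_s$,
\begin{equation}\label{f21}
u_\d(x):=\int_{B(x,\d)}|x-y|^{1-s}\,d\mu(y)\le C\d .
\end{equation}
We also set
$$
P(x,t)=P_\mu(x,t)=\sum_{j\ge0}2^{-j(s+1)}\mu(B(x,2^jt))\asymp\int\Big(1+\frac{|x-y|}t\Big)^{-s-1}d\mu(y).
$$
This quantity changes by a bounded factor if $t$ does, or if $x$ moves by $O(t)$. Moreover,
\begin{equation}\label{f22}
P(x,t)=\mu(B(x,t))+2^{-s-1}P(x,2t).
\end{equation}

Let $\psi_\d(\tau)=\max(\tau,\d^2)^{-(s+1)/2}$ and $K_\d(x)=\psi_\d(|x|^2)\,x$. If $P(0,1)<\infty$, a \emph{field} of
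$\mu$ is a family
$$
v_\d(x)=b+\int[K_\d(x-y)-K_1(-y)]\,d\mu(y),\qquad\d>0,
$$
where $b\in\R^d$ is a constant. We have
\begin{equation}\label{f23}
|Dv_\d(x)|\le C\d^{-s-1}P(x,\d),\qquad|v_\d(x)-v_{\d/8}(x)|\le C\d^{-s}P(x,\d).
\end{equation}
For $\mu\in\Sigma_s$ and a compactly supported Lipschitz vector function $V$, put
\begin{equation}\label{f24}
\RR(V)=\frac12\iint(V(x)-V(y))\cdot(K^s-K_\d)(x-y)\,d\mu(x)\,d\mu(y)+\int V\cdot v_\d\,d\mu .
\end{equation}
Since the kernels are odd, $\RR(V)$ does not depend on $\d$. We call $\mu\in\Sigma_s$ \emph{reflectionless} if it has a
field for which $\RR(V)=0$ for all $V$; compare \cite{JN,NTV1}. When $\mu$ is reflectionless, $v_\d$ always means this
field. The class is invariant under the rescalings $\mu\mapsto t^{-s}\mu(x+t\,\cdot)$.

\begin{lemma}\label{le21}
Let $\mu_i\in\Sigma_s$ converge weakly to $\nu\ne0$. If the measures $\mu_i$ have fields for which $\RR_i(V)\to0$ for
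every $V$, then $\nu$ is reflectionless.
\end{lemma}

\begin{proof}
Take $V=\chi e$ with $\int\chi\,d\nu>0$ and $e$ a constant vector. This shows that the constants $b_i$ are bounded.
Along a subsequence, the fields converge locally uniformly to a field of $\nu$. By \eqref{f21}, the double integral in
\eqref{f24} is $O(\d)$ uniformly in $i$. Hence $\RR(V)=O(\d)$ for $\nu$, and $\d$ is arbitrary.
\end{proof}

A \emph{limit set} of a closed set $S$ is a closed set $S'$ such that
$\dist(\cdot,(S-y_i)/t_i)\to\dist(\cdot,S')$ locally uniformly for some $y_i\in S$ and $t_i\to0$. The \emph{Assouad
dimension} of $S$ is the infimum of those $\beta$ for which every $S\cap B(x,t)$ can be covered by
$C(\beta,S)\l^{-\beta}$ balls of radius $\l t$, $0<\l<1$. It does not increase when we pass to a subset or to a limit
set.

A set is \emph{rectifiable} if countably many Lipschitz images of $\R^n$ cover it up to an $\HH^n$-null set. For the
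standard facts on densities and rectifiability we refer to \cite{M}. Finally,
$$
\beta_\nu(x,t)^2=\inf_L\,t^{-n-2}\int_{B(x,t)}\dist(y,L)^2\,d\nu(y),
$$
where $L$ runs over affine $n$-planes.

\section{Main results}

We treat integer and non-integer $s$ separately. The principal result is the first one.

\begin{theorem}\label{th31}
Let $s=n$ be an integer, $2\le n<d$. Let $\mu\in\Sigma_n$ be a finite measure such that
\begin{equation}\label{f31}
\sup_{\e>0}\|R^s_{\mu,\e}\|_{L^2(\mu)}<\infty .
\end{equation}
Then the restriction of $\mu$ to $\{\Theta^*>0\}$ is carried by a rectifiable set.
\end{theorem}

\begin{corollary}\label{co32}
Let $2\le n<d$, and let $E\subset\R^d$ be a Borel set with $\HH^n(E)<\infty$. If the operators
$\mathfrak R^n_{\mu,\e}$, $\mu=\HH^n|E$, are uniformly bounded in $L^2(\mu)$, then $E$ is rectifiable.
\end{corollary}

Indeed, the upper density of $\HH^n|E$ is positive and finite almost everywhere. So, up to a null set, $E$ is a
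countable union of pieces to which Theorem \ref{th31} applies after normalization.

Corollary \ref{co32} is the non-homogeneous form of the David--Semmes problem. For $n=1$ the statement follows from
\cite{L}, and for $n=d-1$ it is the main theorem of \cite{NTV2}. For $2\le n\le d-2$ it was known for Ahlfors--David
regular sets \cite{O}, and with boundedness replaced by the existence of principal values \cite{T}. Theorem \ref{th31}
shows in particular that \eqref{f31} fails for every nonzero measure in $\Sigma_n$ with positive upper and zero lower
density almost everywhere. In codimension one this was proved in \cite{ENV2}.

\begin{theorem}\label{th33}
Let $s\in(1,d)$ be non-integer. Let $\mu\in\Sigma_s$ be a finite measure satisfying \eqref{f31}. If the Assouad
dimension of $\supp\mu$ is less than $n+1$, then $\Theta^*=0$ $\mu$-almost everywhere.
\end{theorem}

For measures of positive lower density this is contained in \cite{Vi}. For $s>d-1$ it holds with no assumption on the
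support \cite{ENV2}.

Both theorems come from one estimate. Given a closed set $S$, put
$$
r(w)=\dist(w,S),\qquad a(w,y)=\tfrac12(w-y)\cdot\nabla r^2(w)-r^2(w),
$$
$$
W(y,t)=\int_{B(y,t)}\frac{a(w,y)^2}{|w-y|^{d+4}}\,dw .
$$
The quantity $W$ is scale invariant. By Euler's relation, $a(\cdot,y)=0$ almost everywhere exactly when $S$ is a cone
with vertex $y$.

\begin{theorem}\label{th34}
Let $\mu\ne0$ be reflectionless, and let $S=\supp\mu$. Then
\begin{equation}\label{f32}
\int W(y,1)\,e^{-|y|}\,d\mu(y)\le C,\qquad
\int\frac{P(y,t)}{\mu(B(y,t))}\,e^{-|y|}\,d\mu(y)\le C\quad(0<t\le1).
\end{equation}
\end{theorem}

\begin{theorem}\label{th35}
Let $\mu\ne0$ be reflectionless.

I) If $s$ is an integer, then $\mu$ is carried by a rectifiable set.

II) If $s$ is not an integer, then some limit set of $\supp\mu$ contains an $(n+1)$-plane.
\end{theorem}

To pass from $\beta$-numbers to rectifiability we use a theorem of Edelen, Naber and Valtorta. The following form is
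obtained by combining parts A), B) and D) of the Main Theorem in \cite[Section 2.1]{EdNV}.

\begin{theorem}\label{th36}\cite{EdNV}
Let $\nu$ be a finite measure on a compact set $F\subset B(z_0,t_0)$ that vanishes on all rectifiable sets. Let
$t_y\in[0,t_0]$, $y\in F$, satisfy $\nu(B(y,t_y))\le\theta t_y^n$. If
$$
\nu\Big\{y:\int_{t_y}^{2t_0}\beta_\nu(y,t)^2\,\frac{dt}t>M\Big\}\le\Gamma,
$$
then $\nu(F)\le C(d)(\theta+M)t_0^n+\Gamma$.
\end{theorem}

Section 4 contains two a priori estimates for reflectionless measures. Theorems \ref{th34} and \ref{th35} are proved in
Sections 5 and 6. In Section 7 we show that flatness persists at small scales, and in Section 8 we deduce Theorems
\ref{th31} and \ref{th33}. Section 9 deals with capacity.

\section{A priori estimates}

\begin{lemma}\label{le41}
Let $\sigma$ be a probability measure on a set of diameter at most $C\ell$. Suppose that it gives mass at most $1/2$ to
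the $\l\ell$-neighbourhood of every $(n-1)$-plane. Then there is a coordinate subspace $L$ of dimension $n$ such that
$$
\iint|e\cdot(x-y)|\,d\sigma(x)\,d\sigma(y)\ge c(\l)\,\ell\,|e|,\qquad e\in L .
$$
\end{lemma}

\begin{proof}
The covariance matrix of $\sigma$ has $n$ eigenvalues that are at least $\l^2\ell^2/(2d)$. So one of its principal
$n\times n$ minors is at least $c(\l)\ell^{2n}$. On the corresponding subspace, the variance of $e\cdot x$ is at least
$c(\l)\ell^2|e|^2$. It remains to use $|e\cdot(x-y)|\le C\ell|e|$.
\end{proof}

The next estimate matters in balls where the density is small, since there the growth condition says little. The use of
optimal transport in its proof is borrowed from Serre's work on divergence-free positive tensors \cite{S}. Put
$\k=sn/(n+1)$, and note that $n-1\le s-1<\k<s$.

\begin{lemma}\label{le42}
Let $\mu$ be reflectionless. For every ball $B=B(z,t)$ and $0<\l\le1$,
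$$
(\mu\times\mu)\{(x,y)\in B\times B:|x-y|<\l t\}\le C\l^{\k}\mu(2B)P(z,t).
$$
\end{lemma}

\begin{proof}
We may assume that $B=B_1$. Let $\Pi=\mu(B_2)P(0,1)$. For $1\le t\le2$ put
$$
N(t)=\sup_{\ell}\,\ell^{-\k}\sum_Q\mu(Q\cap B_t)^2,
$$
where $\ell\le1$ is dyadic and $Q$ runs over the dyadic cubes of side $\ell$. The function $N$ is bounded because
$\mu\in\Sigma_s$. We have to prove $N(1)\le C\Pi$.

Fix $1\le t<t'\le2$ and $\d=(t'-t)/2$. Let $T$ be a Lipschitz vector function with $|T|\le1$ and
$(T(x)-T(y))\cdot(x-y)\ge0$. We claim that
\begin{equation}\label{f41}
\iint_{B_t\times B_t}(T(x)-T(y))\cdot K^s(x-y)\,d\mu\,d\mu\le\Phi:=C\d^{-s-1}(N(t')+\Pi).
\end{equation}
Take a $\d^{-1}$-Lipschitz cutoff $0\le\chi\le1$ equal to $1$ on $B_t$ and to $0$ outside $B_{t+\d}$. Let
$V=\chi\,(T-\bar T)$, where $\bar T$ is the mean of $T$ with respect to $\chi\mu$. Then $\int V\,d\mu=0$, so
$|\int V\cdot v_\d\,d\mu|\le C\d^{-s-1}\Pi$ by \eqref{f23}. Write
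$$
V(x)-V(y)=\chi(x)(T(x)-T(y))+(\chi(x)-\chi(y))(T(y)-\bar T).
$$
The first summand gives a nonnegative integrand in \eqref{f24}. The second contributes at most
$C\d^{-1}\iint_{B_{t'}\times B_{t'}}|x-y|^{1-s}\le C\d^{-1}N(t')$, since $\k>s-1$. Thus $\RR(V)=0$ gives \eqref{f41}
with $K^s-K_\d$ in place of $K^s$. The part with $K_\d$ is at most $C\d^{-s}\Pi$.

Now fix $\ell$. Let $m_Q=\mu(Q\cap B_t)$, and let $\sigma_Q$ be the normalized restriction of $\mu$ to $Q\cap B_t$.
Call $Q$ \emph{thin} if $\sigma_Q$ fails the hypothesis of Lemma \ref{le41} with a dyadic $\l=\l_0$. For such $Q$, half
of the mass lies in $C\l_0^{1-n}$ cubes of side $\l_0\ell$. By the Cauchy--Schwarz inequality,
$$
\sum_{Q\text{ thin}}m_Q^2\le C\l_0^{1-n}(\l_0\ell)^\k N(t)\le\tfrac12\ell^\k N(t)
$$
once $\l_0$ is fixed small enough.

Divide the other cubes into boundedly many families according to the subspace $L$ from Lemma \ref{le41}, and consider
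one family. Let $\pi$ be the projection onto $L$, $Z=\sum m_Q^2$, and $p_Q=m_Q^2/Z$. Let $x$ be a random point with law
$\sum p_Q\sigma_Q$, and let $\vartheta$ be independent and uniform in $L\cap B_\tau$. By Brenier's theorem \cite{B},
there is a convex $1$-Lipschitz function $\f$ on $L$ such that $\nabla\f(\pi x+\vartheta)$ is uniform in $L\cap B_1$.
The function $T(y)=\mathbb E\nabla\f(\pi y+\vartheta)$ is admissible in \eqref{f41}. Put
$$
D_Q=\iint(T(y)-T(y'))\cdot(y-y')\,d\sigma_Q(y)\,d\sigma_Q(y').
$$
Condition on $x\in Q$ and consider the random affine function
$A(y)=\f(\pi x+\vartheta)+\nabla\f(\pi x+\vartheta)\cdot(y-x)$. The difference $\f(\pi y+\vartheta)-A(y)$ is
nonnegative, and the expectation of its $\sigma_Q$-integral is $D_Q/2$. Hence
$\mathbb E\int|\f(\pi y)-A(y)|\,d\sigma_Q\le D_Q/2+\tau$. For an independent copy $A'$ of $A$, Lemma \ref{le41} gives
$$
c\,\ell\,\mathbb E|\nabla A-\nabla A'|\le\mathbb E\int|A-A'|\,d\sigma_Q\le D_Q+2\tau .
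$$
The conditional law of $\nabla A$ has density at most $C/p_Q$ on $L$. Therefore $D_Q\ge c\,\ell\,p_Q^{1/n}-2\tau$. We
insert this in \eqref{f41}, let $\tau\to0$, and use H\"older's inequality:
$$
C\ell^s\Phi\ge\sum m_Q^2p_Q^{1/n}\ge Z^{1+1/n}\Big(\sum m_Q\Big)^{-2/n}\ge cZ^{1+1/n}\Pi^{-1/n}.
$$
So $Z\le C\ell^\k\Phi^{n/(n+1)}\Pi^{1/(n+1)}$. Adding up the families and absorbing the thin cubes, we get
$$
N(t)\le C\Phi^{n/(n+1)}\Pi^{1/(n+1)}\le\tfrac12N(t')+C(t'-t)^{-C}\Pi .
$$
Iteration along $t_j=2-q^j$, with $q<1$ close enough to $1$, yields $N(1)\le C\Pi$.
\end{proof}

\begin{corollary}\label{co43}
Let $\mu$ be reflectionless and $z\in\supp\mu$.

a) If $P(z,t)\le2\mu(B)$, where $B=B(z,t)$, then there is an $n$-dimensional subspace on which
$$
\|e\|_B:=\mu(B)^{-2}\iint_{B\times B}|e\cdot(y-y')|\,d\mu\,d\mu\ge c\,t\,|e| .
$$

b) For all $t>0$ we have $|v_t(z)|\le Ct^{-s}P(z,t)$.
\end{corollary}

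\begin{proof}
a) If half of $\mu|B$ lies within $\l t$ of an $(n-1)$-plane, the left side in Lemma \ref{le42} is at least
$c\l^{n-1}\mu(B)^2$. This is impossible for small $\l$, so Lemma \ref{le41} applies.

b) Call $t$ doubling if $\mu(B(z,8t))\le8^{d+2}\mu(B(z,t))$. For such $t$ take $\d=t$ and $V=\chi e$ in \eqref{f24},
where $|e|=1$ and $\chi$ is a cutoff between $B(z,t)$ and $B(z,2t)$. By Lemma \ref{le42}, the double integral is at
most $Ct^{-s}\mu(B(z,6t))P(z,t)$ in modulus. Together with \eqref{f23}, this proves b).

Now let $t$ be arbitrary. For $\mu$-almost every $z$ there is a least $k\ge0$ such that $8^{-k}t$ is doubling. For
$j\le k$ we have $\mu(B(z,8^{-j}t))\le8^{-j(d+2)}\mu(B(z,8t))$, whence
$(8^{-j}t)^{-s}P(z,8^{-j}t)\le C8^{-j}t^{-s}P(z,t)$. Summing the second estimate of \eqref{f23} over $j$, we obtain b)
almost everywhere. By continuity it holds on the whole support.
\end{proof}

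\section{Proof of Theorem \ref{th34}}

Almost every $w\notin S$ has a unique nearest point $x\in S$, and $\frac12\nabla r^2(w)=\xi:=w-x$. We consider only
such $w$. For $y\in S$ write $\rho=|w-y|$. Then
\begin{equation}\label{f51}
a=a(w,y)=\xi\cdot(x-y),\qquad|x-y|^2+2a=\rho^2-r^2\ge0 .
\end{equation}

\begin{lemma}\label{le51}
For every $\d>0$ we have $\xi\cdot v_\d(x)\le C\d$.
\end{lemma}

\begin{proof}
For $\tau>0$ put $\chi(y)=(r^2+\tau-|w-y|^2)_+$ and $V(y)=\chi(y)(w-y)$. Then
\begin{multline*}
2(V(y)-V(z))\cdot(y-z)\\
=(\chi(y)-\chi(z))(|w-z|^2-|w-y|^2)-(\chi(y)+\chi(z))|y-z|^2 .
\end{multline*}
The first term on the right is nonnegative. So $\RR(V)=0$ and \eqref{f21} give
$\int V\cdot v_\d\,d\mu\le C\d\int\chi\,d\mu$. As $\tau\to0$, the normalized measure $\chi\mu$ converges to the point
mass at $x$.
\end{proof}

Fix a small $\e>0$ and set
$$
k(\rho,t)=\psi_{\e t}(\rho^2-t^2),\qquad g(w,y)=a\,[\psi_{\e r}(|x-y|^2)-k(\rho,r)],
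$$
and $G(w)=\int g(w,y)\,d\mu(y)$. The function $k$ is homogeneous of degree $-s-1$. Since $\psi_\d$ is non-increasing,
\eqref{f51} shows that $g\ge0$. The growth of $\mu$ gives $G\le C(\e)r$. By the definition of $v_\d$,
\begin{equation}\label{f52}
\xi\cdot v_{\e r}(x)-G(w)=\xi\cdot b+\int[a\,k(\rho,r)-\xi\cdot K_1(-y)]\,d\mu(y).
\end{equation}
The idea is that the right side, suitably weighted, is a divergence in $w$. Integrating it leaves boundary terms, and
the next lemma controls the only dangerous one. Put $\omega(w)=e^{-|w|}$ and
$$
N(w)=\int_{\rho<2r}\max(\rho^2-r^2,\e^2r^2)^{(1-s)/2}\,d\mu(y).
$$

\begin{lemma}\label{le52}
For every $\eta>0$ there is a function $U\ge0$ such that, for $0<r<2$,
\begin{equation}\label{f53}
N(w)\le\eta\,G(w)+\eta\,r^{1-s}P(w,r)+U(w)+C(\eta)\e r,
\end{equation}
and $\int_{t/2<r\le t}U\omega\,dw\le C(\eta)t^{d+1-s}$ for $t\le2$.
\end{lemma}

\begin{proof}
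We may take $\eta$ small, and we may lose a factor $C$ in front of $\eta$. Let $\d=\e r$ and
$D=\max(\rho^2-r^2,\d^2)$. If $D\le\eta|x-y|^2$, then $a\le-|x-y|^2/4$ and $g\ge D^{(1-s)/2}/(8\eta)$. Otherwise
$D^{(1-s)/2}\le C(\eta)|x-y|^{1-s}$. Hence $N\le8\eta G+C(\eta)u_{3r}(x)$. So it suffices to prove \eqref{f53}, for
every $\eta$, with $N$ replaced by
$$
\sum_{\ell\le8r}\ell^{1-s}\mu(B(x,\ell)),\qquad\ell\text{ dyadic}.
$$

Put $q(\ell)=\ell^{1-s}P(x,\ell)$. Call $\ell$ \emph{good} for $x$ if $P(x,\ell)\le2\mu(B(x,\ell))$. By \eqref{f22},
$q(\ell)\le q(2\ell)/2$ when $\ell$ is not good. Take a dyadic $\ell_0\asymp\sqrt\eta\,r$. Then
$$
\sum_{\ell\le\ell_0}q(\ell)\le q(2\ell_0)+2\sum_{\text{good }\ell\le\ell_0}q(\ell).
$$
The term $q(2\ell_0)$ and the terms with $\ell_0<\ell\le8r$ are together at most
$$
C\eta\,r^{1-s}P(w,r)+C(\eta)\,r^{1-s}\mu(B(w,10r)).
$$
By Fubini's theorem, the last summand can be included in $U$. The scales $\ell<\d$ contribute at most $C\d$.

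It remains to treat good $\ell\in[\d,\ell_0]$. Let $Z_\ell$ be a maximal $\ell$-separated set among the points of $S$
for which $\ell$ is good. Choose $z\in Z_\ell$ with $|x-z|<\ell$ and put $B=B(z,\ell)$. Then $B\subset B(x,2\ell)$ and
$q(\ell)\le C\ell^{1-s}\mu(B)$.

Suppose first that $\|w-z\|_B>\ell^2/\eta$. Since $\|x-z\|_B\le2\ell^2$, the mean of $|a|$ over $B$ is at least
$(1/(2\eta)-1)\ell^2$. On the other hand, $a\ge-2\ell^2$ on $B\cap S$ by \eqref{f51}. Therefore
$$
\int_{B\cap\{a\ge4\ell^2\}}a\,d\mu\ge\frac{\ell^2\mu(B)}{4\eta}.
$$
On this set $g\ge\frac12a\max(|x-y|,\d)^{-s-1}$. Multiply by $\ell^{-s-1}$ and sum over $\ell$. For a given $y$ only
scales $\ell\ge\max(|x-y|/2,\d)$ occur, so these $\ell$ contribute at most $C\eta\,G(w)$.

The other scales contribute at most a constant times
$$
U_1(w)=\sum_{\ell\le r}\ \sum_{z\in Z_\ell}\ell^{1-s}\mu(B(z,\ell))\,
\mathbf 1\{|w-z|\le2r,\ \|w-z\|_{B(z,\ell)}\le\ell^2/\eta\}.
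$$
By Corollary \ref{co43}a, the set $\{|e|\le2t:\|e\|_B\le\ell^2/\eta\}$ meets each translate of a certain
$n$-dimensional subspace in a set of diameter at most $C\ell/\eta$. Its volume is thus at most $C(\eta)\ell^nt^{d-n}$.
Since $\int\omega\,d\mu\le C$ and $n+1>s$,
$$
\int_{t/2<r\le t}U_1\omega\,dw\le C(\eta)\sum_{\ell\le t}\ell^{n+1-s}t^{d-n}\le C(\eta)t^{d+1-s}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th34}]
Fix $t_0\in(0,1]$. With a constant $A=A(d,s)$ to be chosen, put
$$
\zeta(t)=\min(t/t_0,1)^d\,e^{At}\quad(t\le1),\qquad\zeta(t)=e^{A-2(t-1)}\quad(t\ge1).
$$
For fixed $y\in S$ and a constant vector $e$ we have, almost everywhere in $w$,
\begin{align}
\Div\Big[(w-y)\int_{\rho/2}^r\zeta(t)t^{s-d}k(\rho,t)\,dt\Big]
&=\zeta(r)r^{s-d-1}a\,k(\rho,r)\notag\\
&\quad+\int_{\rho/2}^r\zeta'(t)t^{s-d+1}k(\rho,t)\,dt,\label{f54}\\
\Div\Big[-e\int_r^\infty\zeta(t)t^{s-d}\,dt\Big]&=\zeta(r)r^{s-d-1}\xi\cdot e.\label{f55}
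\end{align}
The integrals are oriented, and the terms containing $\zeta(r)$ are zero on $S$. To check \eqref{f54}, substitute
$t=\tau\rho$. The vector field becomes $\rho^{-d}(w-y)f(w)$ with
$$
f=\int_{1/2}^{r/\rho}\zeta(\tau\rho)\tau^{s-d}k(1,\tau)\,d\tau .
$$
Its divergence is $\rho^{1-d}\partial_\rho f$, where $\partial_\rho$ is the derivative along rays from $y$. It remains
to note that $\partial_\rho(r/\rho)=a/(r\rho^2)$.

The field in \eqref{f54} is locally Lipschitz away from $y$ and is $O(\rho)$ near $y$. So we may integrate both
identities by parts against $\omega$. Add \eqref{f54} to \eqref{f55} with $e=-K_1(-y)$, integrate in $d\mu(y)$, and add
\eqref{f55} with $e=b$. The integrals converge absolutely: $\zeta(t)=O(t^d)$ at zero, $\zeta$ and $\omega$ decay
exponentially, and the combined kernel is $O(|y|^{-s-1})$ for large $y$, with polynomial dependence on $w$ and $t$. In
view of \eqref{f52}, the result is
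\begin{equation}\label{f56}
\mathcal G+\mathcal F=\mathcal N+\int\omega\,\zeta(r)r^{s-d-1}\,\xi\cdot v_{\e r}(x)\,dw,
\end{equation}
where
\begin{align*}
\mathcal G&=\int\omega\,\zeta(r)r^{s-d-1}G\,dw,\\
\mathcal F&=\int\!\!\int_{t>r}t^{s-d}\,[\,t\zeta'\,\omega\Lambda_t+\zeta\,\nabla\omega\cdot H_t\,]\,dt\,dw,\\
\mathcal N&=\iiint_{\rho/2<t<r}t^{s-d}\,[\,t\zeta'\,\omega+\zeta\,\nabla\omega\cdot(w-y)\,]\,k(\rho,t)\,dt\,d\mu(y)\,dw,\\
\Lambda_t(w)&=\int_{\rho>2t}k(\rho,t)\,d\mu(y),\\
H_t(w)&=b+\int[(w-y)k(\rho,t)\mathbf 1_{\rho>2t}-K_1(-y)]\,d\mu(y).
\end{align*}
By Lemma \ref{le51}, the last term in \eqref{f56} is at most $C(t_0)\e$.

Put $I(t)=t^{-d}\int_{r<t}P(w,t)\,\omega\,dw$. For $t\le4$ this is comparable to $\sum_z\omega(z)P(z,t)$, where $z$
runs over a maximal $t$-separated subset of $S$. Hence $I(t)\asymp I(t')$ when $t\asymp t'$, and the second integral in
\eqref{f32} is at most $CI(t)$. The growth of $\mu$ shows that $\mathcal G$ and $\int_0^1\zeta'I\,dt$ are finite.

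We estimate $\mathcal F$ first. For $t>r(w)$, Corollary \ref{co43}b and \eqref{f23} give
$|H_t(w)|\le Ct^{-s}P(w,t)$. Also $t^{s+1}\Lambda_t(w)\ge cP(w,t)-C\mu(B(w,3t))$. The range $t>1$ contributes a bounded
amount. On $(0,1)$ we have $\zeta'\ge A\zeta$. So, if $A$ is fixed large enough,
\begin{equation}\label{f57}
\mathcal F\ge\int_0^1(c\,\zeta'-C\zeta)I\,dt-C(A)\ge\frac c2\int_0^1\zeta'I\,dt-C .
\end{equation}

In $\mathcal N$ the bracket is at most $t(\zeta'+2\zeta)\omega$, which vanishes for $t>1$. For $t<1$ and $r/2<t<r$ it
is at most $C\widetilde\zeta(r)\omega$, where $\widetilde\zeta(r)=(r+\mathbf 1_{r<2t_0})\zeta(r)$. Since $s>1$,
$$
\int_{\rho/2}^rk(\rho,t)\,dt\le Cr^{-1}\max(\rho^2-r^2,\e^2r^2)^{(1-s)/2},\qquad r\le\rho<2r .
$$
Thus $\mathcal N\le C\int_{0<r<2}\omega\,\widetilde\zeta(r)r^{s-d-1}N\,dw$. We have $\widetilde\zeta\le C\zeta$ on
$(0,2)$. On each dyadic shell $\ell/2<r\le\ell$, $\ell\le2$, we also have
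$\widetilde\zeta(r)\le C\int_{\ell/8}^{\ell/4}\zeta'\,dt$. Lemma \ref{le52} now yields
$$
\mathcal N\le C\eta\,\mathcal G+C\eta\int_0^1\zeta'I\,dt+C(\eta)+C(\eta,t_0)\e .
$$
Fix a small $\eta$ and combine this with \eqref{f56} and \eqref{f57}:
$$
\mathcal G+\int_0^1\zeta'I\,dt\le C+C(t_0)\e .
$$

Let $\e\to0$. We get $I(t_0)\le C$, which is the second estimate in \eqref{f32}. By \eqref{f51} and the mean value
theorem, $\lim_{\e\to0}g\ge c\,a^2\rho^{-s-3}$. Also $r^{s-d-1}\ge\rho^{s-d-1}$. So Fatou's lemma bounds the first
integral in \eqref{f32}, restricted to $r(w)>t_0$, by $C$. Finally, let $t_0\to0$.
\end{proof}

\section{Proof of Theorem \ref{th35}}

Let $S=\supp\mu$. By Theorem \ref{th34} and Egorov's theorem, $\mu$ is carried by countably many compact sets
$F\subset S$ on which $W(y,t)\to0$ uniformly as $t\to0$.

Let $S'$ be a limit set of $S$ with centres $y_i\in F$, and let $r'$ be its distance function. The gradients of the
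rescaled functions $r^2$ converge weakly. So if $z$ is a limit of points of $(F-y_i)/t_i$, then
$(w-z)\cdot\nabla r'^2=2r'^2$ almost everywhere, and $S'$ is a cone with vertex $z$. In particular, $0$ is a vertex. A
cone with vertices $0$ and $z$ is invariant under translations along $z$. Hence the vertices form a linear subspace
$L(S')\subset S'$, and
\begin{equation}\label{f61}
\text{all limits of points of }(F-y_i)/t_i\text{ lie in }L(S').
\end{equation}

\begin{proof}[Proof of part II]
Suppose that no limit set contains an $(n+1)$-plane. Fix $\l>0$. By \eqref{f61}, for all $y\in F$ and all small $t$,
the set $F\cap B(y,t)$ lies within $\l t$ of an $n$-plane. So it can be covered by $C\l^{-n}$ balls of radius $\l t$
centred on $F$. Iterating with small $\l$, we get $\HH^s(F)=0$, because $s>n$. Then $\mu(F)=0$ for every $F$, which is
absurd.
\end{proof}

From now on $s=n$.

\begin{lemma}\label{le61}
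For $\mu$-almost every $y$, no limit set of $S$ with centres $y_i=y$ contains an $(n+1)$-plane.
\end{lemma}

\begin{proof}
We may assume that $y$ is a point of $\mu$-density of some $F$. Put $q_j=\mu(B(y,2^{-j}))/P(y,2^{-j})$. By \eqref{f32}
and Fatou's lemma, we may also assume that $\liminf_{N\to\infty}N^{-1}\sum_{j=1}^Nq_j^{-1}<\infty$. By \eqref{f22},
$$
2^{N(s+1)}P(y,2^{-N})=P(y,1)\prod_{j=1}^N(1-q_j)^{-1}.
$$
The right side therefore grows exponentially along a subsequence. So for all sufficiently small $\eta>0$, the ratio
$\mu(B(y,t))/t^{s+1-\eta}$ is unbounded as $t\to0$. Call a dyadic $t$ a \emph{record} if this ratio at $t$ is at least
as large as at every larger dyadic radius. There are arbitrarily small records.

Let $t_i\to0$ be records. Passing to a subsequence, we may assume that the measures
$\mu(y+t_i\,\cdot)/\mu(B(y,t_i))$ converge weakly to some $\nu$, and that $(S-y)/t_i$ converges to a limit set $S'$.
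Then $\nu(\overline B_1)\ge1$, and the tails of the series for $P$ are uniformly small. By Corollary \ref{co43}b, the
correspondingly normalized fields converge along a subsequence to a field $v'_\d$ of $\nu$, with
$|v'_\d(x)|\le C\d^{-s}P_\nu(x,\d)$ on $S'$. So for every $m$-plane $L\subset S'$ and $\f\in C_0^\infty(L)$,
\begin{equation}\label{f62}
\Big|\int_L\f\,\Div_Lv'_\d\,dx\Big|\le C\d\int_L|\nabla\f(x)|\int\frac{d\nu(z)}{(\d+|x-z|)^{s+1}}\,dx .
\end{equation}
Here $\Div_L$ is the tangential divergence. If $x_L$ denotes the component of $x$ parallel to $L$, then
$$
\Div_LK_\d(x)=\begin{cases}m\,\d^{-s-1},&|x|<\d,\\
\big(m-(s+1)|x_L|^2/|x|^2\big)\,|x|^{-s-1},&|x|>\d.\end{cases}
$$

Suppose that $m=s+1$. Then $\Div_LK_\d\ge0$, and its integral over each translate of $L$ equals the area of the unit
$s$-sphere. Take $\f\ge0$ equal to $1$ on a large ball. The left side of \eqref{f62} is then bounded below as $\d\to0$,
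while the right side is $O(\d\log(1/\d))$. Thus $S'$ contains no $(n+1)$-plane.

It remains to show that the ratios of consecutive records stay bounded, for then every limit set at $y$ is a dilate of
one taken along records. By \eqref{f61}, $\nu$ is supported on $L=L(S')$. It has no atoms by Lemma \ref{le42}, so
$1\le m=\dim L\le s$. Apply \eqref{f62} with a fixed nonzero $\f\ge0$ supported in $B_{1/2}$ and with $\d<1/2$. For
$x\in L$, $|x|>\d$, we have $\Div_LK_\d(x)\le-|x|^{-s-1}$. Therefore
$$
cP_\nu(0,1)\le C\d\,P_\nu(0,1)+C\d^{-s-1}\nu(B_1).
$$
Fixing a small $\d$, we get $P_\nu(0,1)\le C\nu(B_1)$. The same argument works at every scale. By \eqref{f22} it
follows that $\nu(B_\l)\ge c\l^{s+1-\eta_0}$ for dyadic $\l\le1$, where $\eta_0=\eta_0(d,s)>0$.

Take $\eta<\eta_0$, and fix a dyadic $\l$ with $c\l^{\eta-\eta_0}>1$. Then
$\mu(B(y,\l t))>\l^{s+1-\eta}\mu(B(y,t))$ for every sufficiently small record $t$. So there is another record in
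$[\l t,t)$.
\end{proof}

\begin{proof}[Proof of part I]
We follow the best approximation argument of Naber and Valtorta \cite{NV}. Put
$$
M(z,t)=t^{-d-2}\int_{B(z,t)}\xi\otimes\xi\,dw,\qquad\xi=\tfrac12\nabla r^2 .
$$
For $\mu$-almost every $z$, the $d-n$ largest eigenvalues of $M(z,t)$ stay away from zero as $t\to0$. Indeed, otherwise
the distance function of some limit set at $z$ would be constant, inside $B_1$, along an $(n+1)$-dimensional subspace.
Being a cone, that limit set would contain the subspace, contrary to Lemma \ref{le61}.

Suppose that part I fails. Then there is a compact set $F$ of positive measure such that $\mu|F$ vanishes on
rectifiable sets, $W(y,t)\to0$ uniformly on $F$, and these eigenvalues are at least $c_0>0$ for $z\in F$ and $t<t_*$.

Let $\nu$ be the restriction of $\mu$ to any compact subset of $F$. Take $z\in F$, $t<t_*$ and $B=B(z,t)$. Let
$\Gamma=\int_B(y-\bar y)\otimes(y-\bar y)\,d\nu$, where $\bar y$ is the barycentre of $\nu|B$. The function
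$a(w,\cdot)$ is affine with gradient $-\xi$, so $\int_Ba(w,y)^2\,d\nu(y)\ge\Gamma\xi\cdot\xi$. Integrating over
$w\in B$, we get
$$
c_0\,t^{n+2}\beta_\nu(z,t)^2\le\tr(\Gamma M(z,t))\le t^{-d-2}\int_B\int_{B(y,2t)}a(w,y)^2\,dw\,d\nu(y).
$$
If $\nu(B(z,t))\le\theta_0t^n$ for all $z\in\supp\nu$ and $t>0$, Fubini's theorem gives, for $2t_0<t_*$,
\begin{equation}\label{f63}
\int\!\!\int_0^{2t_0}\beta_\nu(z,t)^2\,\frac{dt}t\,d\nu(z)\le\frac{C\theta_0}{c_0}\,\|\nu\|\sup_{y\in F}W(y,4t_0).
\end{equation}

Choose a compact $F'\subset F$ of positive measure and very small diameter. Let $\theta_0$ be the supremum of
$t^{-n}\mu(F'\cap B(z,t))$ over $z\in F'$ and $t>0$. There are a ball $B(z_0,t_0)$ with
$t_0\le2\operatorname{diam}F'$ and a compact subset of $F'\cap B(z_0,t_0)$ of measure at least $\theta_0t_0^n/3$. Let
$\nu$ be the restriction of $\mu$ to this subset. The right side of \eqref{f63} is at most $\tau\theta_0\|\nu\|$, where
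$\tau\to0$ as $\operatorname{diam}F'\to0$. By Chebyshev's inequality, Theorem \ref{th36} applies with $t_y=0$,
$\theta=0$, $M=2\tau\theta_0$ and $\Gamma=\|\nu\|/2$. It gives $\|\nu\|\le C\tau\theta_0t_0^n$, which is false for
small $\tau$.
\end{proof}

\section{Improvement of flatness}

In this section $s=n$. In codimension one, the passage from a single flat ball to rectifiability is due to
Girela-Sarri\'on and Tolsa \cite{GT}. We use the scheme of \cite{O}: divide the heights by the excess and pass to the
equation $(-\Delta)^{1/2}g=0$. There it is carried out for regular measures. We need it without lower regularity and
with a square summable error. The first lemma is a maximum principle argument of the kind used in \cite{JN}.

\begin{lemma}\label{le71}
A reflectionless measure supported on an $n$-plane is a constant multiple of Lebesgue measure on this plane.
\end{lemma}

\begin{proof}
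Let $\mu=f\,dx\ne0$ on $\R^n\subset\R^{n+1}\subset\R^d$, with $f$ bounded, and let $S=\supp\mu$. For a unit vector
$e\in\R^n$, the function $\Psi=\lim_{\d\to0}e\cdot v_\d$ is harmonic in $\R^{n+1}\setminus S$ and even in the last
variable. By Corollary \ref{co43}b and \eqref{f23},
\begin{equation}\label{f71}
|\Psi(x)|\le Ct^{-n}P(x,t)\le C,\qquad t=\dist(x,S).
\end{equation}
So in the upper half-space $\Psi$ is the Poisson integral of its boundary values. By the classical theory, these equal
$\lim e\cdot v_\d$ almost everywhere on $\R^n$. Letting $\d\to0$ in \eqref{f24}, we see that they vanish almost
everywhere on $\{f>0\}$. By Corollary \ref{co43}b, they also vanish at almost every Lebesgue point of $S$ where $f=0$.

Suppose that $M=\sup\Psi>0$. Then $M$ is the supremum over $\R^n\setminus S$. For $x$ in this set and $t=\dist(x,S)$,
Harnack's inequality and \eqref{f71} give
$$
M-\Psi(x)\ge c\,(M-\Psi(x,t/2))\ge cM\int_S\frac{t\,dy}{(t+|x-y|)^{n+1}}\ge cM\Psi(x).
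$$
This is impossible when $\Psi(x)$ is close to $M$. Hence $\Psi=0$ for every $e$. The field is a gradient, so its
vertical component depends only on the height. Up to constants this component is the Poisson integral of $f$, and so
$f$ is constant.
\end{proof}

Now let $\mu\in\Sigma_n$ be finite, and let $h\in L^2(\mu;\R^d)$ satisfy
\begin{equation}\label{f72}
\int V\cdot h\,d\mu=\frac12\iint(V(x)-V(y))\cdot K^s(x-y)\,d\mu\,d\mu
\end{equation}
for all compactly supported Lipschitz $V$. Put
$$
\EE(f,\f)=\frac12\iint\frac{(f(x)-f(y))(\f(x)-\f(y))}{|x-y|^{n+1}}\,d\mu\,d\mu,\qquad\EE(\f)=\EE(\f,\f).
$$
For every affine function $g$, \eqref{f72} says that $\EE(g,\f)=\nabla g\cdot\int\f h\,d\mu$. Define
$$
\alpha(x,t)=t^{-n/2}\sup\Big|\int\f h\,d\mu\Big|,
$$
where the supremum is over Lipschitz functions $\f$ supported in $B(x,t)$ with $\int\f\,d\mu=0$ and
$\int\f^2\,d\mu+t\EE(\f)\le1$. Define also the excess
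$$
X(x,t)=\inf_L\ \sup_{T\ge t}\Big(\frac tT\Big)^{1/2}\Big(T^{-n-2}\int_{B(x,T)}\dist(y,L)^2\,d\mu(y)\Big)^{1/2},
$$
where $L$ runs over affine $n$-planes. Both quantities are invariant under rescaling, and $X(x,t/2)\le CX(x,t)$.

The next lemma is a variant of the Riesz system estimate of \cite{NTV1}.

\begin{lemma}\label{le72}
Let $\theta>0$. For $\mu$-almost every $x$, the sum of $\alpha(x,t)^2$ over all dyadic $t\le1$ with
$\mu(B(x,t))\ge\theta t^n$ is finite.
\end{lemma}

\begin{proof}
Let $\mathcal B_t$ consist of the balls $B(z,2t)$ of measure at least $\theta t^n$, where $z$ runs over a maximal
$t$-separated subset of $\R^d$. Each ball $B(x,t)$ in the statement lies in one of them, and then
$\alpha(x,t)\le C\alpha(z,2t)$. So it suffices to prove Bessel's inequality for any choice of admissible functions
$\f_B$, $B\in\bigcup_t\mathcal B_t$.

Given finitely many coefficients $c_B$, let $\Phi_t=\sum_{\mathcal B_t}c_B\f_B$ and $c_t^2=\sum_{\mathcal B_t}c_B^2$.
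By bounded overlap, $\int\Phi_t^2\,d\mu+t\EE(\Phi_t)\le Cc_t^2$. For $B\in\mathcal B_{t'}$,
$$
\inf_\l\int_B|\Phi_t-\l|^2\,d\mu\le\frac{Ct'}\theta\iint_{B\times B}\frac{|\Phi_t(x)-\Phi_t(y)|^2}{|x-y|^{n+1}}\,d\mu\,d\mu .
$$
Since each $\f_B$ has mean zero, $|\int\Phi_t\Phi_{t'}\,d\mu|\le C(\theta)(t'/t)^{1/2}c_tc_{t'}$ for $t'\le t$. Hence
$\|\sum_t\Phi_t\|_{L^2(\mu)}^2\le C(\theta)\sum_Bc_B^2$, as required.
\end{proof}

\begin{lemma}\label{le73}
For every $\theta>0$ there is a dyadic $A=A(\theta,d)>1$ such that, whenever $\mu(B(x,t))\ge\theta t^n$ and
$X(x,t)\le A^{-n-1}$,
$$
X(x,t/2)\le\tfrac34X(x,t)+C(\theta)\,\alpha(x,At).
$$
\end{lemma}

\begin{proof}
It is enough to prove $X(x,t/2)\le\frac34X(x,t)$ under the additional assumption
$\alpha(x,At)\le A^{-n-1}X(x,t)$. Suppose that this fails for $A_i\to\infty$ and pairs $\mu_i,h_i$, rescaled so that
$x=0$ and $t=1$. Then $X_i=X_i(0,1)$ is positive and tends to zero. After rotations, there are planes $L_i$ parallel to
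$\R^n$ such that
$$
\int_{B_T}\dist(y,L_i)^2\,d\mu_i\le(1+1/i)X_i^2\,T^{n+3},\qquad T\ge1 .
$$
We pass to subsequences freely. Since $\mu_i(B_1)\ge\theta$, the measures $\mu_i$ converge to some $\nu\ne0$ supported
on $\R^n$.

Put $\|\f\|_*^2=\int\f^2\,d\mu_i+\EE_i(\f)$. Subtracting from $\f$ a multiple of a fixed bump function, we find
constant vectors $c_i$ such that
\begin{equation}\label{f73}
\Big|\int\f\,(h_i-c_i)\,d\mu_i\Big|\le o(X_i)\|\f\|_*
\end{equation}
uniformly over Lipschitz $\f$ supported in any fixed ball. By Lemmas \ref{le21} and \ref{le71}, $\nu$ is a positive
multiple of Lebesgue measure on $\R^n$.

Let $g_i$ be one of the $d-n$ normal coordinates relative to $L_i$, divided by $X_i$. Then
\begin{equation}\label{f74}
g_i\text{ is affine},\qquad|\nabla g_i|\le C/X_i,\qquad\int_{B_T}g_i^2\,d\mu_i\le CT^{n+3}\quad(T\ge1).
\end{equation}
So $g_i\mu_i\to g\nu$ weakly, where $\int_{B_T}g^2\,d\nu\le CT^{n+3}$. For $\d\le1$, let $\EE_i^\d$ be the form with
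kernel $|x-y|^{-n-1}-\psi_\d(|x-y|^2)$. Then \eqref{f73} gives
\begin{equation}\label{f75}
\EE_i^\d(g_i,\f)+\int\f\,(\Lambda_ig_i-J_i-\kappa_i)\,d\mu_i=o(1)\|\f\|_* .
\end{equation}
Here the constants $\kappa_i$ do not depend on $\f$ or $\d$, and
$$
\Lambda_i(x)=\int\psi_\d(|x-y|^2)\,d\mu_i(y),\qquad
J_i(x)=\int[\psi_\d(|x-y|^2)-\psi_1(|y|^2)]\,g_i(y)\,d\mu_i(y).
$$
The last kernel is $O(|y|^{-n-2})$ at infinity. So by \eqref{f74}, $\Lambda_i$ and $J_i$ converge locally uniformly to
the same expressions formed with $\nu$ and $g$.

Let $\chi$ be a Lipschitz cutoff equal to $1$ on $B_1$, and let $f_i$ be Lipschitz functions bounded in
$L^2_{\rm loc}(\mu_i)$. The identity
$$
(p-q)(\chi_1^2p-\chi_2^2q)=(\chi_1p-\chi_2q)^2-pq\,(\chi_1-\chi_2)^2
$$
and \eqref{f21} give the first of the following estimates, and the second is elementary:
\begin{equation}\label{f76}
\EE_i^\d(f_i,\chi^2f_i)\ge\EE_i^\d(\chi f_i)-C\d,\qquad
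\|\chi^2f_i\|_*^2\le C(\d)\,(1+\EE_i^\d(\chi f_i)).
\end{equation}
Take $\d=1$ and $\f=\chi^2f_i$ in \eqref{f75}, where $f_i=g_i-\text{const}$ and $\int\f\,d\mu_i=0$. We see that the
energies of $g_i$ are bounded on every ball. The choice $\f=\chi$ then shows that the $\kappa_i$ are bounded.

For fixed $\f\in C_0^\infty$, the Cauchy--Schwarz inequality gives $|\EE_i^\d(g_i,\f)|\le C\sqrt\d$. Let $i\to\infty$
and then $\d\to0$ in \eqref{f75}. We get
$$
\int_{\R^n}g\,(-\Delta)^{1/2}\f\,dx=0\qquad\text{whenever }\int_{\R^n}\f\,dx=0 .
$$
Since $\int|g|(1+|x|)^{-n-2}\,dx<\infty$, this extends by approximation to Schwartz functions whose Fourier transform
vanishes near the origin. So $g$ is a polynomial, and by its growth it is affine.

Extend $g$ to $\R^d$ as a function of the first $n$ coordinates, and replace $g_i$ by $g_i-g$. The properties
\eqref{f74} persist, and so does everything we deduced from them. But now $g_i\mu_i\to0$, whence $J_i\to0$ and
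$\int\chi^2g_i\,d\mu_i\to0$. Use \eqref{f75} and \eqref{f76} with $f_i=g_i$ and $\f=\chi^2g_i$. On $\supp\chi$ the
functions $\Lambda_i$ are bounded below independently of $\d$. We obtain
$\limsup_i\int\chi^2g_i^2\,d\mu_i\le C\d$. Since $\d$ is arbitrary, $\int_{B_T}g_i^2\,d\mu_i\to0$ for every $T$.

Let $L_i'$ be the $n$-plane on which all $d-n$ modified functions $g_i$ vanish. The quantity
$$
X_i^{-1}\Big(T^{-n-2}\int_{B_T}\dist(y,L_i')^2\,d\mu_i\Big)^{1/2}
$$
tends to zero uniformly for $1/2\le T\le T_0$, and it is at most $(1+1/i)T^{1/2}+C$ for $T\ge T_0\ge1$. Hence
$\limsup X_i(0,1/2)/X_i\le2^{-1/2}+CT_0^{-1/2}$. For large $T_0$ this is less than $3/4$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{th31} and \ref{th33}}

Let $\mu\in\Sigma_s$ be finite and satisfy \eqref{f31}. Let $h$ be a weak limit in $L^2(\mu)$ of $-R^s_{\mu,\e}$ along
a sequence $\e\to0$. By antisymmetry and \eqref{f21}, the identity \eqref{f72} holds.

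Let $x$ be a Lebesgue point of $h$ with $\Theta^*(x)>0$. Choose dyadic $t_i\to0$ so that the measures
$\mu_i=t_i^{-s}\mu(x+t_i\,\cdot)$ converge to some $\nu\ne0$. For the field $K_\d*\mu_i-h(x)$ we have
$$
\RR_i(V)=\int V(y)\cdot[h(x+t_iy)-h(x)]\,d\mu_i(y)\to0 .
$$
By Lemma \ref{le21}, $\nu$ is reflectionless.

\begin{proof}[Proof of Theorem \ref{th33}]
Suppose that $\Theta^*>0$ on a set of positive measure, so that $\nu$ exists. By Theorem \ref{th35}, the Assouad
dimension of $\supp\nu$ is at least $n+1$. But $\supp\nu$ lies in a limit set of $\supp\mu$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th31}]
Suppose that the theorem fails. Then there is a set $E_0\subset\{\Theta^*>0\}$ of positive measure such that $\mu|E_0$
vanishes on rectifiable sets. For dyadic $\theta,\tau,t_*$, let $E(\theta,\tau,t_*)$ be the set of $y\in E_0$ for
which the sum in Lemma \ref{le72}, restricted to $t\le t_*$, is at most $\tau^2$. We choose $x\in E_0$ so that all
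these sums converge at $x$, and so that $x$ is a density point of each set $E(\theta,\tau,t_*)$ containing it.

By Theorem \ref{th35}, $\nu$ is carried by a rectifiable set, and $\nu\ll\HH^n$ because $\nu\in\Sigma_n$. So there is
a point $z$ at which the measures $t^{-n}\nu(z+t\,\cdot)$ converge, as $t\to0$, to a positive multiple of Lebesgue
measure on an $n$-plane. Let $\theta_0>0$ be the mass that the limit gives to $B_1$.

Fix small dyadic $\theta$ and $\tau$, and take $A=A(\theta,d)$ from Lemma \ref{le73}. Choose $t_*$ so that
$x\in E(\theta A^{-n},\tau,t_*)$. Fix a sufficiently small dyadic $\l$, and put $z_0=x+t_iz$ and $t_0=\l t_i$. For
large $i$ we have $At_0\le t_*$ and
$$
\mu(B(z_0,t_0))\ge\tfrac12\theta_0t_0^n,\qquad X(y,t_0)\le\tau\quad\text{for all }y\in B(z_0,t_0).
$$
In the definition of $X$, bounded ratios $T/t_0$ are handled by weak convergence, and large ratios by the growth of
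$\mu$. Since $x$ is a density point, for large $i$ there is a compact set
$$
F\subset B(z_0,t_0)\cap E(\theta A^{-n},\tau,t_*)\quad\text{with}\quad\mu(F)\ge\tfrac14\theta_0t_0^n .
$$

For $y\in F$, let $t_y$ be the largest dyadic $t\le t_0$ with $\mu(B(y,t))<\theta t^n$, or $0$ if there is none. The
sum of $\alpha(y,At)^2$ over dyadic $t\in(t_y,t_0]$ is at most $\tau^2$. If $\tau$ is small in terms of $\theta$, then
by induction Lemma \ref{le73} applies at all these scales. It follows that the sum of $X(y,t)^2$ over dyadic
$t\in[t_y,t_0]$ is at most $C(\theta)\tau^2$. Consequently,
$$
\int_{t_y}^{2t_0}\beta_{\mu|F}(y,t)^2\,\frac{dt}t\le C(\theta)\tau^2,\qquad y\in F .
$$
Theorem \ref{th36} with $\Gamma=0$ yields $\theta_0/4\le C(d)(\theta+C(\theta)\tau^2)$. This is false if first
$\theta$ and then $\tau$ are chosen small enough.
\end{proof}

\section{Hausdorff measure and capacity}

For a compact set $E\subset\R^d$, the capacity $\gamma_s(E)$ is the supremum of $|\langle T,1\rangle|$ over
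distributions $T$ supported on $E$ with $\|K^s*T\|_\infty\le1$. Taking only positive measures $T$, we get
$\gamma_{s,+}(E)$. By \cite{P} and \cite[Chapter 5]{V} (see also \cite[Section 11]{ENV1}),
\begin{multline}\label{f91}
\gamma_s(E)\asymp\gamma_{s,+}(E)\\
\asymp\sup\Big\{\|\mu\|:\mu\in\Sigma_s,\ \supp\mu\subset E,\
\sup_\e\|\mathfrak R^s_{\mu,\e}\|_{L^2(\mu)\to L^2(\mu)}\le1\Big\}.
\end{multline}

\begin{corollary}\label{co91}
Let $1<s<d$, and let $E\subset\R^d$ be compact with $\HH^s(E)<\infty$.

I) If $s$ is an integer, then $\gamma_s(E)=0$ if and only if $E$ is purely unrectifiable, that is, meets every
rectifiable set in an $\HH^s$-null set.

II) If $s$ is not an integer and the Assouad dimension of $E$ is less than $n+1$, then $\gamma_s(E)=0$.
\end{corollary}

\begin{proof}
If $\gamma_s(E)>0$, then \eqref{f91} provides a nonzero $\mu\in\Sigma_s$ on $E$ satisfying \eqref{f31}. We have
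$\mu\ll\HH^s$, and $\Theta^*>0$ $\mu$-almost everywhere because $\HH^s(E)<\infty$. Theorems \ref{th31} and \ref{th33}
give II and the ``if'' part of I. Conversely, if $E$ is not purely unrectifiable, it meets a Lipschitz graph in a set of
positive measure. The Riesz transform is bounded in $L^2$ on Lipschitz graphs \cite{CMM}, so $\gamma_s(E)>0$ by
\eqref{f91}.
\end{proof}

Part I is the analogue, in every codimension, of Vitushkin's conjecture for sets of finite length. For $s=d-1$ it is
the description of removable sets for Lipschitz harmonic functions obtained in \cite{NTV2}.

We do not prove the inequality $\gamma_{s,+}(E)\le C\,C_{\frac23(d-s),\frac32}(E)$ for non-integer $s$ asked for in
\cite{ENV1}, where the right side is the Riesz capacity of non-linear potential theory. Part II is a qualitative
consequence of that inequality, and we obtain it only under the assumption on the Assouad dimension. The reason is that
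Theorem \ref{th34} weights each ball by its mass, whereas Wolff's energy weights it by its mass times the square of its
density. To remove the assumption in part II, it would suffice to rule out the reflectionless measures left open by
part II of Theorem \ref{th35}.

\end{document}
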